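\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\dep}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\vdim}{\operatorname{vdim}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Rae}{\RR_{\mathrm{an},\exp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
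\newtheorem{exa}[thm]{Example}

\title[Smoothing ghosts of arbitrary genus]{Smoothing pseudoholomorphic curves\\ with ghosts of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the smoothability of a pseudoholomorphic stable map without multiple components depends only on finite jets of the map and of the almost complex structure, through a condition definable in an o-minimal structure. For a generic almost complex structure, such limits of smooth curves occur in positive codimension. Both results hold in every genus and dimension. Consequently, rigid curves can only accumulate at multiple covers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The space of smooth $J$-holomorphic curves of genus $g$ and class $\beta\neq0$ in a closed symplectic manifold $(X^{2n},\omega)$ has expected real dimension
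\[\vdim=2c_1(\beta)+(2n-6)(1-g).\]
Its compactification by stable maps has boundary strata of much larger dimension, even for generic $J$, because subcurves of positive genus may be contracted. These subcurves are known as \emph{ghosts}. The problem of \emph{sharp compactness} is to determine which stable maps are really limits of smooth curves, and whether these form a set of smaller dimension. It goes back to the beginnings of Gromov--Witten theory, see \cite{RT,Z1,Z2}, and was solved in genus one by A.~Zinger \cite{Z1}. We treat it in every genus and dimension, for limits without multiple components.

Call a $J$-holomorphic stable map $u\colon C\to X$ \emph{smoothable} if it is a Gromov limit of $J_k$-holomorphic maps from smooth curves, for some sequence $J_k\to J$. Its \emph{normalisation} $\tilde u\colon\widetilde C\to X$ is obtained by discarding the contracted components, normalising the rest, and marking the preimages of the nodes (\emph{attaching points}). We say that $u$ is \emph{reduced} if $\tilde u$ is simple, i.e.\ injective away from finitely many points.

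\begin{thm*}
Let $n\geq2$, and let $g$ and $\beta\neq 0$ be arbitrary.
\begin{enumerate}[leftmargin=.7cm]
\item A reduced stable map is smoothable if and only if, for every point $p\in X$ which is the image of a node, the finite jets of $J$ at $p$ and of $\tilde u$ at the attaching points over $p$ lie in a certain set definable in $\Rae$. This set depends only on $n$ and on the pointed curve contracted to $p$. The order of the jets depends only on its dual graph.
\item For generic $J$, the normalisations of the reduced smoothable maps whose nodes have $l$ distinct images lie in countably many submanifolds of dimension at most $\vdim-l$ of the moduli spaces of simple pointed curves.
\end{enumerate}
\end{thm*}

Thus, for generic $J$, a zero-dimensional moduli space of simple curves can fail to be compact only by approaching a curve with a multiple component. It is finite whenever this is impossible. This applies in every genus to classes of area one for an integral symplectic form, and to curves of any degree at least three and genus at most five in $\PP^4$ (Corollary \ref{cor:finite}).

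\subsection{Ghosts and excess dimension}
A connected ghost of genus $h$ with $m$ attaching points absorbs $\delta=h+m-1$ units of arithmetic genus. The normalisation then moves in a family of dimension
\begin{equation}\label{eq:excess}
\vdim+(2n-6)\delta+2m=\vdim+2n\delta-2\mu,\qquad\text{where }\mu=3\delta-m.
\end{equation}
In dimension six the excess is $2m$, so the presence of a singular point is enough to cancel it. From dimension eight onwards it grows with $h$, and we need to find at least $2n\delta-2\mu+1$ conditions on $\tilde u$.

In algebraic geometry they come from a factorisation of the map through a singularity with invariant $\delta$. This imposes $n\delta$ complex conditions, and the singularity varies in the boundary of a $\mu$-dimensional moduli space. A general almost complex manifold has no holomorphic functions with which to express a factorisation. We use an analytic substitute.

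\subsection{Piecewise-linear weights \& o-minimality}
We weight the $\db$-operator by a piecewise-linear function on the metric dual graph, chosen so that the obstructions vanish on every component. Its slopes are bounded independently of the edge lengths. Hence an error of high enough order in the gluing parameters can always be corrected, however many different scales there are.

Up to such an error, every solution near a ghost is given by a bounded number of integrations of algebraic functions. By a theorem of R.~Cluckers and D.~Miller \cite{CM}, these approximate solutions belong to one definable family. O-minimality prevents this family from oscillating as the curve degenerates, and the dimension count above becomes available.

\subsection{Relation to other work and further directions}
\subsubsection{Compactness theorems}
Zinger's criterion in genus one is a linear dependence among first derivatives. He deduces that counts of elliptic curves are finite \cite{Z1}. Genus two was studied by W.~Wang for complex manifolds \cite{Wang}, and by J.~Niu in general \cite{Niu}. In arbitrary genus, A.~Doan and T.~Walpuski \cite{DW} and T.~Ekholm and V.~Shende \cite{ES} proved that a ghost forces a singularity of the image. This rules out ghosts for rigid curves in dimension six, but the codimension of their conditions does not grow with the genus of the ghost. Recently, G.~Xu \cite{Xu} has defined reduced Gromov--Witten invariants in all genera by abstract perturbations, which bypass the description of the limits.

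\subsubsection{Algebraic methods}
Piecewise-linear functions on the dual graph were used to remove the obstructions to smoothing stable maps by D.~Ranganathan, K.~Santos-Parker, and J.~Wise in genus one \cite{RSW}, and by L.~Battistella and F.~Carocci in genus two \cite{BC}. Proposition \ref{prop:vanishing} is an analytic form of this technique. For algebraic maps of arbitrary genus, necessary conditions and sufficient conditions for smoothability were found by F.~Rezaee and M.~Swaminathan \cite{RS1,RS2}. Polynomial interpolation at colliding points, which we apply to $J$, has been used for genericity questions in dynamics, see \cite{GY}.

\subsubsection{What remains open}
We do not treat limits with multiple components, and we do not give explicit equations for our definable sets. The codimension that we obtain is one, whereas a pseudocycle requires two. Accordingly, we make no claim that the finite counts are independent of $J$.

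\subsection{Plan of the paper}
In \S\ref{sec:prelim} we set up the local model of a ghost, recall some facts on definable functions, and prove the vanishing result. In \S\ref{sec:local} we solve the local smoothing problem. In \S\ref{sec:global} we deduce the main theorem and the finiteness statements.

\subsection{Notations and conventions}
We denote by $\cJ$ the space of smooth $\omega$-compatible almost complex structures, with the $C^\infty$ topology. Everything holds for tame structures as well. \emph{Generic} means belonging to a comeagre subset. Stable maps have no markings, and dimensions are real unless otherwise stated. Dual graphs are decorated with the genera of the components. The constants implicit in $\lesssim$ and $O(\cdot)$ never depend on the gluing parameters or on the index of a sequence.

\section{Preliminaries and background material}\label{sec:prelim}

\subsection{Plumbing and the metric dual graph}\label{sec:plumbing}
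Let $p\in X$ be the image of a node of a stable map $u\colon C\to X$. Choose disjoint coordinate discs $\{|x_i|\leq1\}$, $i=1,\ldots,m$, around the attaching points over $p$. Let $S_o\subseteq C$ be the union of these discs and of the components contracted to $p$. Completing each disc to a $\PP^1$ by a \emph{cap} $\{|x_i|>1\}$, we obtain a projective nodal curve $\Sigma_o$, possibly disconnected. Set
\[\delta=m-\chi(\OO_{\Sigma_o}),\qquad\mu=3\delta-m.\]

Marked at $x_i=1$ and $x_i=\infty$, the curve $\Sigma_o$ is stable. Its versal deformation $\{\Sigma_t\}_{t\in T}$, over a small closed polydisc of complex dimension $\mu$, is obtained by plumbing \cite[Ch.~XI]{ACG}. That is, we vary the contracted components, and replace each node $e$ by a \emph{neck} $\{xy=t_e,\ |x|,|y|\leq1\}$. The complement of the necks consists of one \emph{thick piece} for each component. Let $T_0\ni o$ be the locus where all the $t_e$ vanish, and $T^*$ the locus where none does. Countably many families $T_0$ contain all possible curves $\Sigma_o$. We write
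\[S_t(\eps)=\Sigma_t\setminus\textstyle\bigcup_i\{|x_i|>\eps\},\qquad S_t=S_t(1).\]
Norms and integrals refer to a conformal metric which is $|dx|/|x|$ on the necks and varies smoothly with $t\in T$ on the thick pieces. These metrics have uniformly bounded geometry.

Let $\Gamma$ be the dual graph of $\Sigma_o$. We call the $m$ vertices corresponding to the caps \emph{outer}, and the others \emph{inner}. For $t\in T^*$, give the edge $e$ length $-\log|t_e|$. Collapsing the thick pieces and the circles of the necks maps $\Sigma_t$ to this metric graph, and we use this map to pull functions back. Let $\dep$ be the distance from the set of outer vertices, and put
\[\rho=e^{-\dep}.\]
Each edge consists of one or two \emph{segments} on which $\dep$ is linear, of slope $\pm1$. If there are two, they meet at a local maximum, which we call a \emph{peak}. The function $\rho$ and the positions of the peaks are semialgebraic in the plumbing coordinates. If $|t_e|\leq\eps^2$ for all $e$, then $\rho=|x_i|$ on $\{\eps\leq|x_i|\leq1\}$, and $\rho\leq\eps$ on $S_t(\eps)$.

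Choose a point of $S_t$ over each inner vertex and each peak, and call these points the \emph{centres}. We allow repetitions, so that their number $n_\Gamma$ depends only on $\Gamma$. From any $z\in S_t$ a centre can be reached by moving inside a thick piece, or along one segment in the direction of increasing $\dep$. Therefore, for $\alpha>0$ and a map $f\colon S_t\to\CC^n$,
\begin{equation}\label{eq:centres}
|df|\lesssim\rho^\alpha\quad\Longrightarrow\quad\min_{z'\text{ a centre}}|f(z)-f(z')|\lesssim\rho(z)^\alpha.
\end{equation}
Similarly, the oscillation of such an $f$ on each connected component of $S_t(\eps)$ is $O(\eps^\alpha)$.

We fix the following constants, which depend only on $\Gamma$. Let $\alpha\in(0,\frac13)$ be irrational, let $M=\max_v(2g(v)+3\val(v))$, and set
\[r=2+M\cdot\#\{\text{inner vertices}\},\qquad N=2r+2,\qquad L=\lceil N/\alpha\rceil,\qquad K=Ln_\Gamma-1.\]

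\subsection{The equation in a chart}\label{sec:equation}
Let $V$ be the space of symmetric complex $n\times n$ matrices (all matrices, in the tame case), and let $\BB\subseteq V$ be the open unit ball for the operator norm. For $A\in\BB$ set $\Phi_A(\xi)=\xi+A\bar\xi$. In a Darboux chart, the formula $J=\Phi_A^{-1}i\Phi_A$ identifies compatible almost complex structures with smooth maps $A$ to $\BB$. A map $f$ is $J$-holomorphic if and only if
\[\cE(A,f):=\db f+A(f)\overline{\partial f}=0.\]
In terms of $\eta=\Phi_{A(f)}\xi$, the derivative of $\cE(A,\cdot)$ at any $C^1$ map $f$ is
\begin{equation}\label{eq:linearised}
\xi\longmapsto D_B\eta:=\db\eta+B\eta,\qquad B\eta=(dA(f)\xi)\,\overline{\partial f}-\db(A\circ f)\,\bar\xi.
\end{equation}
Here $B$ is real-linear, and $|B|\lesssim|df|$ as long as $A$ is bounded in $C^1$ and $A(f)$ stays in a compact subset of $\BB$.

The \emph{transposed equation} is the real Cauchy--Riemann equation for $\CC^n$-valued $(1,0)$-forms $\zeta$ characterised by
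\begin{equation}\label{eq:transpose}
d\re(\eta\cdot\zeta)=\re(D_B\eta\wedge\zeta)\quad\text{for all }\eta,
\end{equation}
where values are multiplied by the standard bilinear form on $\CC^n$.

Let $\Poly$ be the space of real polynomial maps $\CC^n\to V$ of degree at most $K$. Our space of jets is
\[\cX=\Poly\times(\CC^n)^{m(r+1)}.\]
Suppose that $A$ is a germ at $p$, and that $u_1,\ldots,u_m$ are germs of $J$-holomorphic discs with $u_i(0)=p$. The \emph{jet} of these data is the point $(a,c)\in\cX$, where $a$ is the Taylor polynomial of $A$ at $p$, and $c_{i,0},\ldots,c_{i,r}$ are the Taylor coefficients of $u_i|_\RR$.

In each degree $j$, the equation expresses all Taylor coefficients of $\Phi_{A(p)}u_i$, except that of $x_i^j$, in terms of those of lower degree. Hence the Taylor polynomial of $u_i$ of degree $r$ is a smooth semialgebraic function $P_i=P_i(a,c)$. It is defined whenever $a(c_{i,0})\in\BB$, and it satisfies
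\begin{equation}\label{eq:formal}
\cE(a,P_i)=O(|x_i|^{r+1})
\end{equation}
in the cylindrical norm. If only $c_{i,j}$ is varied, the variation $\dot P_i$ satisfies
\begin{equation}\label{eq:leading}
\Phi_{a(P_i)}\dot P_i=\Phi_{a(p)}(\dot c_{i,j})\,x_i^j+O(|x_i|^{j+1}).
\end{equation}

\subsection{Definable functions and interpolation}\label{sec:definable}
\emph{Definable} refers to the real field expanded by restricted analytic functions and the exponential. This structure, $\Rae$, is o-minimal and has analytic cell decomposition \cite{vdDM}. We use cell decomposition, definable choice, and the monotonicity theorem freely \cite{vdD}, together with the following two facts.
\begin{enumerate}[label=(O\arabic*),leftmargin=1.1cm]
\item\label{O1} A definable family of continuous functions, parametrised by an open cube $U$, is jointly continuous over a dense definable open subset of $U$ \cite[Ch.~6, \S2]{vdD}.
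\item\label{O2} If $\varphi$ ranges in a definable family of functions on subsets of a bounded cube, then $\int|\partial_s\varphi|\,ds\leq C\sup|\varphi|$, with $C$ depending only on the family.
\end{enumerate}
In \ref{O2}, $\partial_s$ is the gradient, which exists almost everywhere. The inequality holds because the number of intervals of monotonicity on a coordinate line is uniformly bounded. For the same reason, a continuous definable function is absolutely continuous on compact line segments and belongs to $W^{1,1}_{\mathrm{loc}}$.

\emph{Subanalytic} means globally subanalytic. A function is \emph{constructible} if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. Constructible functions are definable.

\begin{thm}[{\cite[Theorem 1.3]{CM}}]\label{thm:CM}
If $\varphi(s,y)$ is constructible, and integrable in $y$ for every $s$, then $\int\varphi(s,y)\,dy$ is constructible.
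\end{thm}

\begin{thm}[{\cite{Ke,MM}}]\label{thm:Kergin}
To $K+1$ points of a Euclidean ball and a $C^K$ function $\varphi$ on the ball one can associate a polynomial of degree at most $K$, linearly in $\varphi$ and continuously in all the data. It has the same derivatives of order less than $j$ as $\varphi$ at each point repeated $j$ times.
\end{thm}

This is the \emph{Kergin interpolant}. It is the Taylor polynomial when all the points coincide. We shall always apply it to the images of the $n_\Gamma$ centres, each repeated $L$ times.

\subsection{$h^1$-vanishing}
We denote by $L^4_\lambda$ and $W^{1,4}_\lambda$ the spaces with norms $\|e^\lambda\nu\|_{L^4}$ and $\|e^\lambda\eta\|_{L^4}+\|e^\lambda d\eta\|_{L^4}$. No boundary conditions are imposed.

\begin{prop}\label{prop:vanishing}
There are $\kappa,C>0$ with the following property. Let $0<\eps_0\leq1$, and let $t\in T^*$ satisfy $|t_e|\leq\kappa\eps_0^2$ for all $e$. Then there is an $r$-Lipschitz function $\lambda$ on $S_t(\eps_0)$, with $0\leq\lambda\leq r\dep$, such that
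\[D_B\colon W^{1,4}_\lambda(S_t(\eps_0))\to L^4_\lambda(S_t(\eps_0))\]
has a right inverse of norm at most $C$ whenever $\|B\|_{L^\infty}\leq\kappa$.
\end{prop}
\begin{proof}
Rescaling the $x_i$ identifies $S_t(\eps_0)$ with some $S_{t'}$ and decreases $\dep$, so we may assume that $\eps_0=1$. By a Neumann series, we may also assume that $B=0$.

\noindent\emph{The weight:} For an inner vertex $v$, let $G_v$ be the Green function of the metric graph. It is linear on the edges and vanishes at the outer vertices. Its outgoing slopes add up to $-1$ at $v$, and to $0$ at the other inner vertices. These slopes form an acyclic flow of total mass one, so they lie in $[-1,1]$, and $0\leq G_v\leq\dep$. Set
\[\lambda=\theta\dep+M\sum_vG_v,\qquad\theta\in[1,2].\]
Then $\lambda$ is $r$-Lipschitz and $0\leq\lambda\leq r\dep$. If $\Gamma$ has $E$ edges, there are at most $2E$ slopes, each of the form $\pm\theta+\text{const}$. We may therefore choose $\theta$ so that all of them are at distance at least $1/(8E)$ from $\ZZ$.

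\noindent\emph{The models:} It is enough to find uniformly bounded right inverses along a subsequence of any given sequence in which all $t_e\to0$. We may assume that $t$ and the slopes converge, and that each segment either has bounded length or has length tending to infinity. We absorb the bounded segments into the adjacent inner vertices. The surface then breaks into a punctured closed curve for each inner vertex, a twice punctured sphere for each remaining peak, and a half-cylinder for each outer vertex. We extend $\lambda$ linearly along their ends.

As the slopes are not integers, $\db$ is Fredholm on the weighted spaces of each punctured curve \cite{LM}. Its cokernel is dual to the space of holomorphic one-forms having a pole of order at most $\lfloor s\rfloor+1$ at each puncture of outgoing slope $s$. These are the sections of a line bundle. At an inner vertex $v$ the slopes add up to at most $2\val(v)-M$, so its degree is at most
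\[2g(v)-2+3\val(v)-M<0.\]
At a peak they add up to $-2\theta$, so its degree is at most $-2\theta<0$. Hence $\db$ is surjective in both cases. On a half-cylinder, extend the datum by zero to the whole cylinder, where $\db$ is invertible for a linear weight of non-integral slope. All these right inverses are uniformly bounded, since changing the slopes slightly amounts to a small perturbation of order zero.

\noindent\emph{Gluing:} Cut a given form at the midpoints of the long segments, and solve the equation for each piece on its model. Multiply each solution by a cutoff function which decreases linearly to zero along the quarter of each segment following the midpoint. On its support the weight of the model is comparable to $e^\lambda$. The derivatives of the cutoff functions tend to zero, so the sum of these solutions defines a bounded right inverse up to an error of norm $o(1)$. A Neumann series removes the error.
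\end{proof}

\begin{cor}\label{cor:growth}
In the situation of Proposition \ref{prop:vanishing}, extend $B$ by zero to $\Sigma_t$. Let $H$ be the space of solutions of the transposed equation on $\Sigma_t$ with at most simple poles at the points $x_i=\infty$. Then $\dim H\geq2n\delta$, and every $\zeta\in H$ satisfies
\[|\zeta|\lesssim\rho^{-r}\|\zeta\|\quad\text{on }S_t(\eps_0),\qquad\text{where }\|\zeta\|=\sup_{\partial S_t(\eps_0)}|\zeta|.\]
\end{cor}
\begin{proof}
The real index is $2n\chi(\omega_{\Sigma_t}(\sum_i\infty_i))=2n\delta$ by Riemann--Roch. Given $\nu\in L^4_\lambda$, solve $D_B\eta=\nu$ with the right inverse. Since $\lambda\geq0$, we have $\sup|\eta|\lesssim\|\nu\|_{L^4_\lambda}$. By \eqref{eq:transpose} and Stokes' theorem,
\[\Big|\re\int\nu\wedge\zeta\Big|\lesssim\|\zeta\|\,\|\nu\|_{L^4_\lambda}.\]
Thus $\|e^{-\lambda}\zeta\|_{L^{4/3}}\lesssim\|\zeta\|$. On $\{|x_i|\geq\eps_0\}$, the coefficient of $\zeta$ with respect to $dx_i/x_i$ is bounded by $\|\zeta\|$, by the maximum principle. Interior elliptic estimates now give $|\zeta|\lesssim e^\lambda\|\zeta\|\leq\rho^{-r}\|\zeta\|$.
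\end{proof}

\section{The local smoothing problem}\label{sec:local}

\begin{dfn}\label{def:local}
Germs $(A,u_1,\ldots,u_m)$ as in \S\ref{sec:equation} are \emph{smoothable along $o\in T_0$} if there exist $\eps_0>0$, points $t_k\to o$ of $T^*$, maps $A_k\to A$ converging smoothly on a ball around $p$, and maps $u^k$ from $S_{t_k}(\eps_0)$ to this ball, such that:
\begin{itemize}[leftmargin=.5cm]
\item $\cE(A_k,u^k)=0$;
\item $u^k\to u_i$ smoothly on compact subsets of $\{0<|x_i|<\eps_0\}$;
\item $\lim_{\eps\to0}\limsup_k\sup_{S_{t_k}(\eps)}|u^k-p|=0$.
\end{itemize}
\end{dfn}

This is Gromov convergence near $S_o$, written in plumbing coordinates as in \cite[\S10]{FO}.

\subsection{The statements and strategy}

\begin{thm}\label{thm:criterion}
There is a definable family of subsets $Z_o\subseteq\cX$, $o\in T_0$, such that $(A,u_1,\ldots,u_m)$ is smoothable along $o$ if and only if its jet belongs to $Z_o$.
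\end{thm}

\begin{thm}\label{thm:dimension}
The definable set $Z=\bigcup_{o\in T_0}Z_o$ has codimension at least $2n\delta-2\mu+1$ in $\cX$.
\end{thm}

We define $Z_o$ as the set of limits of a definable family of approximate solutions, with error $O(\rho^N)$. Measuring the error by $\rho$ allows us to treat all scales at once. We first show that every solution is close to a member of this family, and then that its members can be corrected to solutions. Finally, we differentiate the family and pair the result with the $2n\delta$ forms of Corollary \ref{cor:growth}. One of the $2\mu$ real moduli of the curve is used up in passing to the limit.

\subsection{Tame potential theory}
Fix a finite holomorphic atlas of the family $\{\Sigma_t\}$. Since $T$ is compact and the family extends to a larger polydisc, the atlas may be taken to be subanalytic. We call a collection of functions, or forms, on the curves $\Sigma_t$, $t\in T^*$, \emph{tame} if it is contained in a constructible family, with a subanalytic parameter space over $T^*$, in which each member is bounded. The bounds need not be uniform. Sums, products, and arbitrary scalar multiples of members of tame collections form tame collections. We regard the Laplacian of a function as a two-form.

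\begin{lem}\label{lem:poisson}
If the Laplacians of a collection of $C^1$ functions $f$ are tame, then so are the functions $f$ and their differentials.
\end{lem}
\begin{proof}
A pluri-log-canonical embedding maps our family subanalytically to a semialgebraic family of smooth projective curves. We work on one connected component, of genus $h$. Let $F$ range over a constructible family of bounded two-forms containing the Laplacians. By Theorem \ref{thm:CM}, we can subtract a constructible multiple of a fixed subanalytic form so that $\int F=0$ for every member. This does not alter the Laplacians.

Choose semialgebraically distinct points $q_0,\ldots,q_h$ such that no non-zero holomorphic one-form vanishes at $q_1,\ldots,q_h$. For any other point $q$, let $\varpi_q$ be the unique one-form which has simple poles at $q$ and $q_0$, of residues $1$ and $-1$, and vanishes at $q_1,\ldots,q_h$. This is the classical Cauchy kernel of the curve. It depends algebraically on all the data. As a function of $q$, $\varpi_q(z)$ has at most simple poles, at $z,q_1,\ldots,q_h$. Therefore
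\[\vartheta(z)=\int_q\varpi_q(z)\,F(q)\qquad(z\neq q_0)\]
converges, and is constructible. It is bounded, because its residue at $q_0$ is $-\int F=0$. Moreover, $\db\vartheta$ is a universal non-zero multiple of $F$.

If $F=\Delta f$, it follows that $\partial f$ is a multiple of $\vartheta$ plus a holomorphic one-form. Holomorphic one-forms make up a semialgebraic family, and the value at $q_0$ can be included among the parameters. Taking real and imaginary parts, we find that the forms $df$ are tame.

Finally, choose a semialgebraic family of paths from $q_0$ to the points of the curve, using semialgebraic triviality. Their lengths are bounded on each curve. Integrating along them, and applying Theorem \ref{thm:CM} again, we see that the functions $f$ are tame.
\end{proof}

\begin{lem}\label{lem:parametrix}
Let $b>0$ not be an integer. There is a tame family of finite-dimensional spaces $E_t$ of two-forms such that every form $F$ on $\Sigma_t$ with $|F|\leq\rho^b$ can be written as
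\[F=\Delta w+F',\qquad F'\in E_t,\quad w\in C^1,\quad|w|+|dw|\lesssim\rho^b.\]
\end{lem}
\begin{proof}
It is enough to achieve this with $|F'|\lesssim\rho^b$ and a remainder bounded by $\frac12\rho^b$, for we can then iterate.

On the cylinder with coordinate $x=e^{-s-i\phi}$, the Laplacian has the fundamental solution
\[G=\frac1{2\pi}\Big(\log|1-x|+\re\sum_{0<j<b}\frac{x^j}{j}\Big),\]
and $e^{bs}(|G|+|dG|)$ is integrable. On each segment, $\rho$ is a constant multiple of $e^{-s}$ for a suitable orientation. On each segment of length at least two, convolve the restriction of $F$ with $G$, and cut the result off along the bands of unit length at its two ends. We are reduced to a form $F_1=O(\rho^b)$ supported on these bands, the short segments, and the thick pieces.

This region is covered by a bounded number of coordinate discs of uniform geometry, on whose doubles $\rho$ is comparable to a constant. Partition it subanalytically into parts contained in single discs, and subdivide each part into cells by a square grid of mesh $\gamma$. Let $E_t$ consist of the forms supported on this region whose coefficient is constant on every cell. For fixed $\gamma$ this is a tame family. Let $F'$ be given by the averages of $F_1$ on the cells.

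If a function bounded by one has mean zero on every cell of a disc, its Newton potential has $C^1$ norm $O(\gamma|\log\gamma|)$ on the doubled disc. Indeed, the cells within distance $3\gamma$ of the pole contribute $O(\gamma)$. On a cell at distance $R>3\gamma$, the kernel and its gradient oscillate by $O(\gamma/R^2)$. Now take the Newton potential of each part of $F_1-F'$, and cut it off in the doubled disc. The remainder is $O(\gamma|\log\gamma|\,\rho^b)$, and we conclude by fixing $\gamma$ small.
\end{proof}

\subsection{First step: the approximation}
Let $(t_k,A_k,u^k)$ be a sequence as in Definition \ref{def:local}. We are free to shrink $\eps_0$ and to discard finitely many terms.

\begin{lem}\label{lem:decay}
We have $|du^k|\lesssim\rho^\alpha$.
\end{lem}
\begin{proof}
Use linear coordinates in which $J(p)=i$, and let $\omega_0$ be the standard form in these coordinates. For small $\eps_0$ and large $k$, $J_k$ is so close to $i$ along $u^k$ that $|du^k|^2\leq3(u^k)^*\omega_0$ as densities. Set $\mathsf E(R)=\int_{\dep>R}|du^k|^2$. For all but finitely many $R$, the boundary of $\{\dep>R\}$ is a union of circles in the necks. By Stokes' theorem and Wirtinger's inequality on each circle,
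\[\mathsf E(R)\leq\frac32\int_{\dep=R}|du^k|^2=-\frac32\mathsf E'(R).\]
At $R=-\log\eps_0$ the middle term is bounded in $k$. Since $\mathsf E$ is non-increasing, we obtain $\mathsf E(R)\lesssim e^{-2R/3}$. The mean value inequality \cite[Lemma 4.3.1]{MS} gives $|du^k|\lesssim\rho^{1/3}$.
\end{proof}

Let $v^k\colon\Sigma_{t_k}\to\CC^n$ be the product of $u^k$ with a fixed cutoff function which is supported in $S_{t_k}(\eps_0)$ and equal to one on $S_{t_k}(\eps_0/2)$.

\begin{prop}\label{prop:approx}
There is a definable family $\mathfrak F$ of $C^1$ maps $\Sigma_t\to\CC^n$, $t\in T^*$, with the following property. For every sequence as above, there are $f_k\in\mathfrak F$ with
\[|v^k-f_k|+|d(v^k-f_k)|\lesssim\rho^N.\]
The implicit constant depends on the sequence, but $\mathfrak F$ does not.
\end{prop}
\begin{proof}
Taking the exterior derivative of $du^k\circ j=J_k(u^k)\,du^k$ gives an equation
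\[\Delta u^k=Q_k(u^k)(du^k\wedge du^k),\]
where the tensor $Q_k$ consists of first derivatives of $J_k$. The images of the centres under $u^k$ tend to $p$. Let $Q_k'$ be the Kergin interpolant of $Q_k$ at these points. The functions $Q_k-Q_k'$ are bounded in $C^L$ and vanish to order $L$ there. By \eqref{eq:centres},
\begin{equation}\label{eq:interp}
(Q_k-Q_k')(u^k)=O(\rho^{L\alpha})=O(\rho^N).
\end{equation}

We prove the statement with exponent $b=2\alpha,3\alpha,\ldots,L\alpha$ in place of $N$, with $f_k$ and $df_k$ in tame collections depending only on $b$. Suppose that
\begin{equation}\label{eq:induction}
\Delta v^k=F_k+O(\rho^b),
\end{equation}
with $F_k$ in such a collection. For $b=2\alpha$ this holds with $F_k=0$, by Lemma \ref{lem:decay}. Write the error as $\Delta w_k+F_k'$ using Lemma \ref{lem:parametrix}, and put $f_k=v^k-w_k$. Then $\Delta f_k=F_k+F_k'$, so $f_k$ and $df_k$ are tame by Lemma \ref{lem:poisson}. This proves the statement for $b$.

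If $b<L\alpha$, then Lemma \ref{lem:decay} and \eqref{eq:interp} give
\[\Delta v^k=Q_k'(f_k)(df_k\wedge df_k)+O(\rho^{b+\alpha})\]
on $S_{t_k}(\eps_0/2)$. On its complement the same formula holds because all terms are bounded and $\rho\geq\eps_0/2$. As $Q_k'$ is a polynomial of degree at most $K$, this is \eqref{eq:induction} for $b+\alpha$.

At the last stage, let $\mathfrak F$ consist of the $C^1$ members of the constructible family obtained.
\end{proof}

\begin{dfn}\label{def:Z}
A point $(a,c)\in\cX$ belongs to $Z_o$ if all the $c_{i,0}$ are equal to one point $p$ with $a(p)\in\BB$, and there is a constant $C$ with the following property. For every $\eps\in(0,1)$ there are $t\in T^*$, $a'\in\Poly$, and a member $f\colon\Sigma_t\to\CC^n$ of $\mathfrak F$ such that:
\begin{enumerate}[label=(Z\arabic*),leftmargin=1.1cm]
\item\label{Z1} $|t-o|\leq\eps^2$ and $|a'-a|\leq\eps$;
\item\label{Z2} $|df|\leq C\rho^\alpha$ and $|\cE(a',f)|\leq C\rho^N$ on $S_t$;
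\item\label{Z3} $|f-P_i|+|d(f-P_i)|\leq C|x_i|^{r+1}$ on $\{\eps\leq|x_i|\leq1\}$, where $P_i=P_i(a,c)$.
\end{enumerate}
\end{dfn}

These are first-order conditions on definable objects, so the family $Z_o$ is definable. They imply that
\begin{equation}\label{eq:nearp}
|f-p|\lesssim\eps_1^\alpha\quad\text{on }S_t(\eps_1),\text{ for }\eps\leq\eps_1\leq1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:criterion}: necessity]
Take $f_k$ from Proposition \ref{prop:approx}. Let $a_k$ be the Kergin interpolant of $A_k$ at the images of the centres under $u^k$. It converges to the Taylor polynomial $a$ of $A$ at $p$, and $(A_k-a_k)(u^k)=O(\rho^N)$ as in \eqref{eq:interp}. Thus $(t_k,a_k,f_k)$ satisfies \ref{Z2} with a fixed constant. Given $\eps$, it satisfies \ref{Z1} for large $k$. It also satisfies \ref{Z3} for large $k$, with a constant independent of $\eps$, as we see by comparing $f_k$, $u^k$, $u_i$, and $P_i$ in turn. On $\{|x_i|\geq\eps_0/2\}$, these inequalities only require that everything be bounded.
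\end{proof}

\subsection{Second step: the correction}
The following completes the proof of Theorem \ref{thm:criterion}.

\begin{prop}\label{prop:correction}
If the jet of $(A,u_1,\ldots,u_m)$ lies in $Z_o$, these germs are smoothable along $o$. We may take any sufficiently small $\eps_0$, and then require $A_k=A$ outside any given neighbourhood of $p$.
\end{prop}
\begin{proof}
Choose $(t_k,a_k,f_k)$ as in Definition \ref{def:Z} for a sequence $\eps_k\to0$. By \eqref{eq:nearp}, the images of the centres under $f_k$ tend to $p$. Let $a_k^\circ$ be the Kergin interpolant of $A$ at these points, and set
\[A_k=A+\chi\cdot(a_k-a_k^\circ),\]
where $\chi$ is supported in the given neighbourhood and equals one near $p$. Both $a_k$ and $a_k^\circ$ tend to $a$, so $A_k\to A$ smoothly. Near $p$ we have $A_k-a_k=A-a_k^\circ$.

Choose $\eps_k'\geq\eps_k$ tending to zero so slowly that $(\eps_k')^{-r}\sup|A_k-A|\to0$. Let $\tilde f_k$ be equal to $f_k$ on $S_{t_k}(\eps_k')$ and to $u_i$ on $\{|x_i|\geq2\eps_k'\}$, and interpolate between them by a cutoff function. We have:
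\begin{itemize}[leftmargin=.5cm]
\item $|\cE(A_k,\tilde f_k)|\lesssim\rho^N$ on $S_{t_k}(\eps_k')$, by \ref{Z2} and \eqref{eq:centres};
\item $|\cE(A_k,\tilde f_k)|\lesssim|x_i|\sup|A_k-A|$ on $\{2\eps_k'\leq|x_i|\leq\eps_0\}$;
\item the latter bound with an additional term $(\eps_k')^{r+1}$ on the bands in between, by \ref{Z3}.
\end{itemize}
Hence $\|\rho^{-r}\cE(A_k,\tilde f_k)\|_{L^4}\to0$.

Since $|d\tilde f_k|\lesssim\rho^\alpha$, the coefficient $B$ in \eqref{eq:linearised} is bounded by $\kappa$ on $S_{t_k}(\eps_0)$ if $\eps_0$ is small and $k$ is large. Let $\lambda$ be given by Proposition \ref{prop:vanishing}, and consider the maps
\[W^{1,4}_\lambda\to L^4_\lambda,\qquad\xi\mapsto\cE(A_k,\tilde f_k+\xi),\]
defined near the origin. Their values at $0$ tend to zero, as $e^\lambda\leq\rho^{-r}$. Their derivatives at $0$ have uniformly bounded right inverses. Their derivatives are also uniformly Lipschitz, because $W^{1,4}_\lambda$ embeds uniformly in $C^0$. The implicit function theorem \cite[Proposition A.3.4]{MS} provides zeroes $\xi_k\to0$. By elliptic regularity and \eqref{eq:nearp}, the maps $u^k=\tilde f_k+\xi_k$ satisfy Definition \ref{def:local}.
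\end{proof}

\subsection{Third step: the dimension}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
Assume that $Z$ is not empty. Choose a bounded open cube $U\subseteq\RR^{\dim Z}$ and a definable $C^1$ embedding $s\mapsto(a(s),c(s))$ of $U$ into $Z$.

\smallskip
\noindent\emph{Freezing one modulus:} By definable choice, the data $(t,a',f)$ of Definition \ref{def:Z} can be taken to depend definably on $(s,\eps)$, and $o$ and $C$ on $s$. Fix an edge $e$. For each $s$, the function $\eps\mapsto|t_e|$ is positive and tends to zero, so it is continuous and strictly increasing near zero. We may therefore use $\tau=|t_e|$ as a parameter in place of $\eps$.

After shrinking $U$, we may assume that $C$ is constant and that this reparametrisation is defined for all $\tau$ below a fixed threshold. By \ref{O1}, we may also assume that $\eps(s,\tau)\to0$ uniformly in $s$ as $\tau\to0$. Fixing a sequence $\tau_k\to0$, we obtain data $(t_k,a_k,f_k)(s)$, all in one definable family, which satisfy \ref{Z1}--\ref{Z3} with numbers $\eps_k\to0$ independent of $s$. Moreover,
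\begin{equation}\label{eq:frozen}
|t_{k,e}(s)|=\tau_k\quad\text{for all }s\in U.
\end{equation}

\smallskip
\noindent\emph{Differentiating the estimates:} Cover $S_t$ by finitely many coordinate discs around the thick pieces, and by the two annuli $\{\frac12|t_{e'}|^{1/2}<|x|\leq1\}$ of each neck $e'$. On these annuli $\rho\leq4|x|$, and we use the frame $d\bar x/\bar x$. Derivatives in $s$ are taken in these charts. Write $\cE_k=\cE(a_k,f_k)$, and set
\begin{multline*}
I_k(s)=\sum_{\text{charts}}\int\frac{|\partial_s\cE_k|}{\rho^{r+1}}
+\sum_i\int_{\eps_k\leq|x_i|\leq1}\frac{|\partial_s(f_k-P_i)|}{|x_i|^{r+1/2}}
+\frac{|\partial_s(a_k-a)|}{\eps_k}.
\end{multline*}
We claim that $\int_UI_k\,ds$ is bounded. For the last two terms this follows from \ref{O2}, \ref{Z1}, and \ref{Z3}, on integrating in $s$ first. For the first, let $\psi$ be a real component of $\cE_k$, and put $\varphi=|\psi|^{1/2}$. Then $\varphi\lesssim\rho^{N/2}=\rho^{r+1}$, and therefore
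\[|\partial_s\psi|\,\rho^{-r-1}\lesssim|\partial_s\varphi|\]
almost everywhere. By \ref{O2}, the integral of the right-hand side in $s$ is $O(\sup_s\varphi)$. This is $O(1)$ on the discs and $O(|x|^{r+1})$ on the annuli, so its integral over each chart is bounded.

By \ref{O1}, away from a closed null subset of $U$, the maps $t_k$ and $a_k$ are $C^1$, while $f_k$ and its differential along the curve are jointly continuous. The latter two thus belong to $W^{1,1}_{\mathrm{loc}}$ in all the variables. Distributional derivatives commute, so, for almost every $s$, $\partial_sf_k$ is of class $W^{1,1}_{\mathrm{loc}}$ in each chart, and $\partial_s\cE_k$ is given by the chain rule. By Fatou's lemma, we can fix an $s$ with these properties for all $k$, and a subsequence along which $I_k(s)$ is bounded.

Let $W_k$ be the space of directions $\sigma\in\RR^{\dim Z}$ with $\partial_\sigma t_k=0$ and $\partial_\sigma a_k=0$ at this point. Passing to a subsequence, $W_k$ converges to a subspace $W$ of the same dimension. By \eqref{eq:frozen},
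\begin{equation}\label{eq:W}
\dim W\geq\dim Z-(2\mu-1)-\dim\Poly.
\end{equation}
Since $\partial_sa_k\to\partial_sa$, we have $\partial_\sigma a=0$ for $\sigma\in W$. Hence $\sigma\mapsto\partial_\sigma c$ embeds $W$ into $(\CC^n)^{m(r+1)}$. In view of \eqref{eq:W}, it remains to show that its image has codimension at least $2n\delta$.

\smallskip
\noindent\emph{The limit of the obstruction spaces:} Let $B_k$ be the coefficient \eqref{eq:linearised} associated to $(a_k,f_k)$. By \ref{Z2} and \eqref{eq:nearp}, it is well defined and bounded by $\kappa$ on $S_{t_k}(\eps_0)$, for small $\eps_0$ and large $k$. Choose a subspace $H_k$ of dimension $2n\delta$ of the space in Corollary \ref{cor:growth}.

Along a subsequence, $B_k$ converges weakly-$*$ on each punctured disc $\{0<|x_i|\leq\eps_0\}$ to some $B_\infty$, which we extend by zero. By \ref{Z3}, $B_\infty$ differs on this disc by $O(|x_i|^{r+1})$ from the coefficient associated to $(a,P_i)$. In particular, it is bounded in the flat coordinate $x_i$, independently of $\eps_0$.

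By Corollary \ref{cor:growth} and elliptic estimates, any bounded sequence $\zeta_k\in H_k$ has a subsequence converging locally uniformly on the $m$ punctured spheres $\{x_i\neq0\}$, in the frames $dx_i/x_i$. This preserves the norm. Thus, along a subsequence, $H_k$ converges to a space $H_\infty$ of dimension $2n\delta$. Its elements $\zeta=(\zeta_i)$ solve the transposed equation for $B_\infty$, have at most simple poles at infinity, and satisfy $|\zeta_i|\lesssim|x_i|^{-r}$ near zero.

\smallskip
\noindent\emph{The residue pairing:} Let $\chi_\eps$ be equal to one on $S_t(\eps)$, supported in $S_t(2\eps)$, and given by a fixed function of $|x_i|/\eps$ in between. Put
\[\langle\zeta,\eta\rangle_\eps=\re\int d\chi_\eps\wedge(\eta\cdot\zeta).\]
This involves only the bands $\{\eps\leq|x_i|\leq2\eps\}$. For $\dot c\in(\CC^n)^{m(r+1)}$, let $\dot P_i$ be the corresponding variation of $P_i$ at fixed $a$, and let $\eta(\dot c)=(\Phi_{a(P_i)}\dot P_i)_i$. Differentiating \eqref{eq:formal} gives $D_{B_\infty}\eta(\dot c)=O(|x_i|^{r+1})$. By \eqref{eq:transpose}, the limit
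\[\langle\zeta,\dot c\rangle=\lim_{\eps\to0}\langle\zeta,\eta(\dot c)\rangle_\eps\]
therefore exists for all $\zeta\in H_\infty$.

We claim that $\langle\zeta,\cdot\rangle\neq0$ if $\zeta\neq0$. By the Carleman similarity principle \cite[\S2.3]{MS}, applied to $x_i^{r+1}\zeta_i$, either $\zeta_i$ extends over zero, or
\[\zeta_i=(w+o(1))\,x_i^{-j-1}dx_i\qquad\text{with }w\neq0\text{ and }0\leq j\leq r.\]
In the second case, vary only $c_{i,j}$. By \eqref{eq:leading}, the pairing equals $\pm\re(2\pi\sqrt{-1}\,w\cdot\Phi_{a(p)}\dot c_{i,j})$, which is not identically zero. In the first case, $\zeta_i$ is a section of $\OO_{\PP^1}(-1)^{\oplus n}$ annihilated by a perturbation of the invertible operator $\db$. The perturbation is bounded and supported in $\{|x_i|\leq\eps_0\}$, so it is small in $L^4(\PP^1)$. If $\eps_0$ was chosen small enough, then $\zeta_i=0$. This proves the claim. The annihilator of $H_\infty$ in $(\CC^n)^{m(r+1)}$ thus has codimension $2n\delta$.

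\smallskip
\noindent\emph{Conclusion:} Let $\sigma\in W$ and $\zeta\in H_\infty$ be the limits of $\sigma_k\in W_k$ and $\zeta_k\in H_k$. Since $\partial_{\sigma_k}t_k=0$, differentiation in the direction $\sigma_k$ does not depend on the chart. Hence
\[\eta_k=\Phi_{a_k(f_k)}\partial_{\sigma_k}f_k\]
is a well-defined $W^{1,1}$ function on $S_{t_k}(\eps_0)$. Since also $\partial_{\sigma_k}a_k=0$, we have $D_{B_k}\eta_k=\partial_{\sigma_k}\cE_k$. Fix $\eps<\eps_0/2$. For large $k$, we have $\rho\leq2\eps$ on the support of $\chi_\eps$, so \eqref{eq:transpose} and the bound on $I_k$ give
\[|\langle\zeta_k,\eta_k\rangle_\eps|=\Big|\re\int\chi_\eps\,D_{B_k}\eta_k\wedge\zeta_k\Big|\lesssim\int_{S_{t_k}(2\eps)}|\partial_{\sigma_k}\cE_k|\,\rho^{-r}\lesssim\eps.\]
Replacing $\partial_{\sigma_k}f_k$ by $\partial_{\sigma_k}P_i$ changes the pairing by $O(\eps^{-r}\eps^{r+1/2})$, again by the bound on $I_k$. Replacing $a_k(f_k)$ by $a(P_i)$ then changes it by $O(\eps^{-r}(\eps_k+\eps^{r+1}))$. Letting $k\to\infty$, we obtain
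\[\langle\zeta,\eta(\partial_\sigma c)\rangle_\eps=O(\eps^{1/2}).\]
Hence $\partial_\sigma c$ annihilates $H_\infty$, as required.
\end{proof}

\section{The boundary of the space of smooth curves}\label{sec:global}

\subsection{The smoothability criterion}
Let $u\colon C\to X$ be a stable map, and let $p_1,\ldots,p_l$ be the distinct images of its nodes. After choosing Darboux charts at these points and coordinates at the attaching points, each $p_j$ determines a curve $\Sigma_{o_j}$, numbers $\delta_j$ and $\mu_j$, and a jet in a space $\cX_j$.

\begin{thm}\label{thm:global}
If $u$ is smoothable, its jet at $p_j$ lies in $Z_{o_j}$ for every $j$. If $u$ is reduced, the converse holds.
\end{thm}
\begin{proof}
The first statement follows from Theorem \ref{thm:criterion}. For the converse, recall that the simple map $\tilde u$ has finitely many critical and non-injective points \cite[Appendix E]{MS}. Choose disjoint discs of small radius $\eps_0$ around all the points of $\tilde u^{-1}\{p_1,\ldots,p_l\}$, containing no such point except possibly their centres. Choose disjoint neighbourhoods of the $p_j$ whose preimages lie in the concentric discs of radius $\eps_0/4$.

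Proposition \ref{prop:correction} gives $J_k\to J$, equal to $J$ outside these neighbourhoods, together with $J_k$-holomorphic smoothings of $u$ near each $S_{o_j}$. On the discs which are not centred at attaching points the linearised operator is surjective, so there too $u$ is a limit of $J_k$-holomorphic maps. Patch all these maps to $u$ along the annuli $\{\eps_0/2\leq|x|\leq3\eps_0/4\}$.

We obtain maps from smooth curves which converge to $u$. They are $J_k$-holomorphic except on the annuli, where the error tends to zero smoothly. Near the annuli they are symplectic embeddings, and the rest of the curve stays a definite distance away. Along these embeddings, redefine $J_k$ to be the complex structure of the curve on the tangent planes, and a nearby compatible structure on their symplectic complements. Make no change where the error vanishes, and extend the modification to tubular neighbourhoods. It tends to zero smoothly, and it makes the maps holomorphic.
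\end{proof}

\subsection{Generic almost complex structures}
Fix the topological type of the pointed curve $\widetilde C$, the homology classes of its components, and a partition of its marked points into $l$ groups. Consider the universal moduli space of pairs $(J,\tilde u)$ with $\tilde u$ simple, and such that the first points of the groups have distinct images $p_1,\ldots,p_l$.

Locally on this space we can fix Darboux charts around the $p_j$, and represent the complex structures of $\widetilde C$ by a slice which is constant near the marked points. This defines a \emph{jet map} to $\prod_j\cX_j$, where we do not require the points of one group to have the same image. Countably many such open sets cover the universal moduli space. The next lemma is a variant of a standard result, see e.g.\ \cite[\S6]{CMo}.

\begin{lem}\label{lem:submersion}
The jet map is a submersion.
\end{lem}
\begin{proof}
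Near each marked point, the linearised equation, with any right-hand side, has a local solution with any prescribed $r$-jet along the real axis. Near each $p_j$, the Taylor polynomial of $J$ can be varied arbitrarily. Thus any variation of the jets is realised by a pair $(\dot J,\xi)$ which solves the linearised equation near the marked points $q_i$.

The remaining error is a form with values in $\tilde u^*TX(-(r+1)\sum q_i)$. On this bundle the linearised operator induces a real Cauchy--Riemann operator with bounded coefficients. Together with the variations of $J$ supported away from the $p_j$, it is surjective from $W^{1,4}$ to $L^4$. Indeed, as in \cite[Proposition 3.2.1]{MS}, an element of the cokernel vanishes on an open set of injective points of each component, hence everywhere by unique continuation. We can therefore remove the error without changing the jets.
\end{proof}

\begin{thm}\label{thm:generic}
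For generic $J\in\cJ$ the following holds, for all $g$, $\beta$, and $l$. The normalisations of the reduced smoothable stable maps of genus $g$ and class $\beta$ whose nodes have $l$ distinct images lie in countably many submanifolds, of dimension at most $\vdim-l$, of the moduli spaces of simple pointed $J$-holomorphic curves.
\end{thm}
\begin{proof}
Choose countably many families $T_0$ as in \S\ref{sec:plumbing}, and decompose each of the corresponding sets $Z$ into finitely many analytic cells. By Lemma \ref{lem:submersion} and the usual Sard--Smale argument \cite[Ch.~3]{MS}, for generic $J$ all simple curves are regular, and all jet maps, restricted to the moduli spaces of $J$, are transverse to all products of cells.

We have $\chi(\OO_{\widetilde C})=1-g+\sum_j\delta_j$. As in \eqref{eq:excess}, the moduli space containing $\tilde u$ therefore has dimension $\vdim+\sum_j(2n\delta_j-2\mu_j)$. By Theorems \ref{thm:global} and \ref{thm:dimension}, $\tilde u$ lies in the preimage of a product of cells of codimension at least $\sum_j(2n\delta_j-2\mu_j+1)$.
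\end{proof}

\subsection{Finiteness}
By \emph{constraints} we mean a finite, possibly empty, collection of smooth maps $Y_i\to X$ from closed manifolds, such that $\sum_i(2n-2-\dim Y_i)=\vdim$.

\begin{cor}\label{cor:finite}
Let $J$ be generic, and let the constraints be generic for this $J$. Then any Gromov limit of a sequence of distinct simple $J$-holomorphic curves of genus $g$ and class $\beta$ meeting all the constraints is non-reduced. There are only finitely many such curves in each of the following cases:
\begin{enumerate}[leftmargin=.7cm]
\item $[\omega]$ is integral and $\omega(\beta)=1$; more generally, no $J$-holomorphic cycle of class $\beta$ has a multiple component;
\item $n\geq3$, $[\omega]$ is a positive multiple of $c_1$, and the positive generator $N_X$ of $c_1(H_2(X,\ZZ))$ satisfies $(n-3)g\leq N_X$ and $2N_X<c_1(\beta)$.
\end{enumerate}
\end{cor}
\begin{proof}
Consider the moduli space of simple curves, and the countably many manifolds of Theorem \ref{thm:generic}. Over each of them, take the fibre power of the universal curve with one factor for each constraint. For generic constraints, its evaluation map is transverse to the map from $\prod_iY_i$. Hence no member of a family of dimension less than $\vdim$ meets all the constraints, and the simple curves of genus $g$ which do are isolated.

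The image of a Gromov limit still meets all the constraints. A reduced limit with nodes is thus excluded by Theorem \ref{thm:generic}, and one without nodes by isolation. This proves the first statement, and case (1) follows by Gromov compactness.

In case (2), suppose that a limit is not reduced. Its image is a connected curve with $q$ simple components, of total Chern number $c_1(\beta)-\ell$, where $\ell\geq N_X$. Adding the components one at a time, we find disjoint groups of $m_j\geq2$ points of its normalisation, each group having a common image, with $\sum_j(m_j-1)=q-1$. For generic $J$ these incidences are transverse, by the proof of Lemma \ref{lem:submersion}. Each group changes the dimension by $2m_j-2n(m_j-1)\leq(4-2n)(m_j-1)$. So the image belongs to one of countably many families of dimension at most
\[2c_1(\beta)-2\ell+(2n-6)q+(4-2n)(q-1)=\vdim+2\big((n-3)g-\ell-(q-1)\big).\]
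This is less than $\vdim$ if $q\geq2$. It is so if $q=1$ as well, since then $\ell\geq c_1(\beta)/2>N_X$. No member of these families meets all of a generic collection of constraints, which is a contradiction.
\end{proof}

\begin{exa}
Case (2) covers the curves of degree at least three and genus $g\leq5$ in $\PP^4$, or genus $g\leq3$ in $\PP^5$. Case (1) places no bound on the genus. For instance, give the lines in the two factors of $\PP^2\times\PP^2$ areas $2$ and $3$. For $j\geq0$, the class $(3j+2,-2j-1)$ has area one, and its expected dimension vanishes in genus $3j+4$.
\end{exa}

\end{document}
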